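\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\calF}{\mathcal{F}}
\allowdisplaybreaks

\begin{document}
\title{Tight Sum-of-Squares Bounds for Cliques in Random Graphs\\ at Every Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
The degree-$2$ Sum-of-Squares (SoS) relaxation of the clique number is the Lov\'asz-Theta function, and its value on $G(n,p)$ has order $\sqrt{np}$ for $p\le 1/2$. At degree $2d$, conditioning on $d-1$ vertices improves this to $\sqrt{np^d}$. At $p=1/2$ conditioning is known to be essentially all that the Lov\'asz--Schrijver hierarchy can do. We show that SoS does much better, and we determine how much better.
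\begin{enumerate}
\item For every fixed $d$ and all $n^{-\gamma_d}\le p\le 1/2$, the degree-$2d$ value of $G(n,p)$ is $\sqrt n\,p^{\beta_d}$ up to polylogarithmic factors. The exponents are explicit rational numbers $\frac12,\frac32,\frac52,\frac{79}{22},\dots$, and $\beta_d=\frac54d-O(\log d)$.
\item On $G(n,1/2)$, degree $(\frac85+o_\varepsilon(1))\,\varepsilon\log_2 n$ suffices to refute cliques of size $n^{1/2-\varepsilon}$. Conditioning needs degree $4\varepsilon\log_2 n$.
\end{enumerate}
The upper bounds come from a recursion showing that pseudo-moments of large sets must fluctuate more and more strongly. The lower bound uses a moment matrix supported on a finite family of shapes, defined by an isoperimetric condition that mirrors this recursion.

\section{Introduction}

Semidefinite hierarchies trade running time for accuracy, and the clique number of a random graph is the standard test of the rate at which they do so. The strongest hierarchy in common use is Sum-of-Squares.

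\begin{definition}[Degree-$2d$ SoS for clique]\label{def:sos}
For a graph $G$ on $[n]$, let $\SoS_{2d}(G)$ be the maximum of $\sum_i\rho(\{i\})$ over real functions $\rho$ on the subsets of $[n]$ of size at most $2d$ such that
\begin{enumerate}
\item $\rho(\emptyset)=1$, and $\rho(R)=0$ unless $R$ is a clique of $G$;
\item the moment matrix $M[S,T]=\rho(S\cup T)$, indexed by $|S|,|T|\le d$, is positive semidefinite.
\end{enumerate}
\end{definition}

The first level $\SoS_2(G)$ is the Lov\'asz-Theta function of the complement of $G$ \cite{Lov79}. Juh\'asz \cite{Juh82} found its order of magnitude on random graphs. Potechin and Xu \cite{PX26} recently proved that it is $(1+o(1))\sqrt n$ on $G(n,1/2)$, and presented this as a step towards sharp phase transitions at higher degrees.

Much less is known above the first level. The standard upper bound conditions on $d-1$ vertices and applies the theta function to their common neighborhood, following Alon, Krivelevich and Sudakov \cite{AKS98}. Each vertex gains a factor $\sqrt p$. Feige and Krauthgamer \cite{FK03} proved that at $p=1/2$ this is essentially the true rate for the Lov\'asz--Schrijver hierarchy.

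For lower bounds, Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK19} showed that $\SoS_{2d}(G(n,1/2))\ge n^{1/2-O(\sqrt{d/\log n})}$; see also \cite{Pang21}. At degree $4$ the bound is $\tilde\Omega(\sqrt n)$ \cite{HKPRS18}, recently improved to $\Omega(\sqrt n)$ \cite{XFQT26}. Lower bounds for independent sets in sparse graphs appear in \cite{JPRTX21,KPX24}. These results say that higher degrees cannot improve much on degree $2$. They do not identify the improvement, which leaves a basic question:
\begin{center}
\emph{How much does each level of SoS gain on a random graph?}
\end{center}

\subsection{Our Results}

For $r\ge0$ put
\[
v_r=\max(\lfloor r/2\rfloor-1,0),\qquad e_r=rv_r+\binom{v_r}{2},
\]
and define
\begin{equation}\label{eq:beta}
\beta_d=\max_{0\le\ell<d}\ \frac{d(3d-1)/2+\sum_{i<\ell}2^ie_{2d-i}}{2\left(d+\sum_{i<\ell}2^iv_{2d-i}\right)} .
\end{equation}
The first values are $\beta_1=\frac12$, $\beta_2=\frac32$, $\beta_3=\frac52$ and $\beta_4=\frac{79}{22}$. In general $\beta_d=\frac54d-O(\log d)$ (Lemma~\ref{lem:asymp}). Logarithms are in base $2$.

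\paragraph{The Value of Every Fixed Level}

\begin{theorem}[Main Theorem]\label{thm:main}
For every $d\ge1$ there are $\gamma_d,C_d>0$ such that, if $n^{-\gamma_d}\le p\le1/2$ and $G\sim G(n,p)$, then with high probability
\[
(\log n)^{-C_d}\sqrt n\,p^{\beta_d}\ \le\ \SoS_{2d}(G)\ \le\ (\log n)^{C_d}\sqrt n\,p^{\beta_d}.
\]
\end{theorem}

In particular, for fixed $0<\gamma\le\gamma_d$ the value on $G(n,n^{-\gamma})$ is $n^{1/2-\beta_d\gamma+o(1)}$. Conditioning gives the exponent $d/2$ in place of $\beta_d$. It is therefore polynomially suboptimal already at degree $4$, and asymptotically SoS converges $5/2$ times as fast. To our knowledge, the exponent of $p$ was not previously known for any $d\ge2$.

\paragraph{Growing Degree on $G(n,1/2)$}
The same rate is achieved on $G(n,1/2)$, all the way to logarithmic degree.

\begin{theorem}\label{thm:half}
There are $c,C>0$ such that, if $1\le d\le c\log n$ and $G\sim G(n,1/2)$, then with high probability
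\[
\SoS_{2d}(G)\le\sqrt n\cdot2^{-5d/4+\Delta},\qquad \Delta=C\left(\log\log n+\frac{d^2}{\log n}\log\frac{\log n}{d}\right).
\]
\end{theorem}

\begin{corollary}\label{cor:eps}
For every small fixed $\varepsilon>0$, SoS of degree $\big(\frac85+O(\varepsilon\log\frac1\varepsilon)\big)\varepsilon\log n$ certifies with high probability that $G(n,1/2)$ has no clique of size $n^{1/2-\varepsilon}$.
\end{corollary}

\paragraph{What Is Not Proved}
Theorem~\ref{thm:main} shows that $5/4$ is the true rate when $d$ is large but fixed and $p$ is small. We expect it to be the true rate in Theorem~\ref{thm:half} as well, but we do not prove a matching lower bound for growing $d$. We also do not determine the polylogarithmic factors. At $p=1/2$ and fixed $d$, Theorem~\ref{thm:main} says only that the value is $\tilde\Theta(\sqrt n)$.

\paragraph{Discussion of Related Techniques}
The first step of our upper bound is a relative of Kelner's polynomial, which was used to show that an early candidate witness is not positive semidefinite (see \cite{HKPRS18,BHK19}). Kunisky and Mao \cite{KM26} obtain faster planted clique algorithms from signed counts of graphs of bounded treewidth. Our certificates are also tree-like, but they are for refutation, and the SoS degree rather than the treewidth limits their shape.

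The lower bound uses the canonical factorization and the recursive treatment of intersection terms from \cite{BHK19,PR20}. Its norm estimate is the trace method for graph matrices \cite{AMP20,JPRTX21}, with vertex factors assigned block by block as in \cite{KPX24,PX26}. The positivity of our coefficients is an instance of reflection positivity of homomorphism functions \cite{FLS07}. The new ingredients are the recursion of Section~\ref{sec:upper} and the matching family of shapes in Section~\ref{sec:lower}.

\section{Preliminaries and Technical Overview}

Let $G_e\in\{0,1\}$ indicate the edge $e$. We write $x^R=\prod_{i\in R}x_i$, reduce polynomials by $x_i^2=x_i$, and set $\pE[x^R]=\rho(R)$. Positive semidefiniteness gives the Cauchy--Schwarz inequality for polynomials of degree at most $d$. It follows that $0\le\rho(S)\le1$ for $|S|\le d$, and that $|\rho(R)|\le1$ for all $R$.

When $d$ is fixed, $O(\cdot)$ may depend on $d$, and $\lesssim$ hides a factor $(\log n)^{O(1)}$. We take $\gamma_d$ so small that each factor written $p^{-O(1)}$ is negligible next to $n^{1/8}$. The next three subsections are informal and are not used in the proofs.

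\subsection{Beating Conditioning at Degree Four}

Consider the sum of squares
\[
\sum_w\Big(\sum_{i,j}(G_{iw}-p)(G_{jw}-p)\,x_ix_j\Big)^2 .
\]
On a clique of size $k$ it is at least about $k^5$, and degree-$4$ SoS can prove this by Cauchy--Schwarz against $x_w$. The coefficient of $x_ix_jx_{i'}x_{j'}$ is a centered sum over $w$, of typical size $\sqrt{np^4}$. Only the coefficients on $4$-cliques matter, and each edge $ij$ lies in about $n^2p^5$ of these. So the relevant matrix has norm about $\sqrt{np^4}\sqrt{n^2p^5}$. This gives $k^5\lesssim k^2n^{3/2}p^{9/2}$, that is, $k\lesssim\sqrt n\,p^{3/2}$.

\subsection{Where the Exponent Comes From}

In general, split an $r$-set into two halves and join both to a set $W$ of new vertices. If $W$ is smaller than each half, Cauchy--Schwarz through $W$ forces $\rho$ on $r$-sets to fluctuate at least as much as the \emph{square} of its fluctuation on smaller sets. The best choice has $|W|=v_r$, creates $e_r$ edges, and uses two sets of size $r-1$. Write $k=\kappa\sqrt n$. Each new vertex multiplies the variance by $\kappa^2$, and each new edge multiplies it by $1/p$.

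Iterating for $\ell$ rounds builds a binary tree. The fluctuation on $2d$-sets cannot exceed what positive semidefiniteness allows, and balancing the two bounds gives \eqref{eq:beta}. Near the root there are about $2d+d/2$ edges per new vertex, which explains the threshold $\kappa^2\approx p^{5d/2}$.

\subsection{Our Construction of a Witness Matrix}

Pseudo-calibration \cite{BHK19} includes all shapes up to a given size. Dense shapes then make the variance too large for our purpose. We keep only the shapes in which every set of internal vertices is as small and as sparse, relative to its boundary, as the recursion above permits. This family is finite. It is closed under gluing along minimum separators and under taking pieces.

Restricting the family destroys the exact factorization that pseudo-calibration enjoys. To compensate, we choose the coefficients so that \emph{every} left shape receives positive semidefinite mass of its own. All error terms can then be charged one at a time.

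\subsection{Putting Everything Together}

Sections~\ref{sec:upper} and~\ref{sec:lower} prove the following statements.

\begin{proposition}\label{prop:fixed}
For fixed $d$ and $n^{-\gamma_d}\le p\le1/2$, we have $\E\,\SoS_{2d}(G)\lesssim\sqrt n\,p^{\beta_d}$.
\end{proposition}

\begin{proposition}\label{prop:growing}
There are $c,C_2,C>0$ such that, for $p=1/2$ and $C_2\log\log n\le d\le c\log n$, we have $\E\,\SoS_{2d}(G)\le\sqrt n\,2^{-5d/4+\Delta}$, with $\Delta$ as in Theorem~\ref{thm:half}.
\end{proposition}

\begin{proposition}\label{prop:lower}
For fixed $d$ and $n^{-\gamma_d}\le p\le1/2$, with high probability $\SoS_{2d}(G)\gtrsim\sqrt n\,p^{\beta_d}$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:half} and Corollary~\ref{cor:eps}]
Markov's inequality turns the two bounds in expectation into bounds with high probability, at the cost of a factor $\log n$. For $d<C_2\log\log n$, Theorem~\ref{thm:half} follows from $\SoS_{2d}(G)\le\SoS_2(G)=O(\sqrt n)$ \cite{Juh82}, after enlarging $C$. For the corollary take $d=\frac45\varepsilon(1+C'\varepsilon\log\frac1\varepsilon)\log n$, rounded up, with $C'$ a large constant.
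\end{proof}

\section{Upper Bounds via Forced Fluctuations}\label{sec:upper}

Throughout this section $n$ is large, $d\le\log n$, $p\le1/2$ and $np^{3d}\ge1$. Let $\rho=\rho_G$ be the optimal solution of least Euclidean norm. It is unique, so it is equivariant under relabeling the vertices. Put
\[
N_s=n(n-1)\cdots(n-s+1)\,\E\rho([s]),\qquad k=\max_{1\le s\le d}N_s^{1/s}.
\]
Since $\E\,\SoS_{2d}(G)=N_1\le k$, it suffices to bound $k$. We will assume $k\ge k_0$, for a suitable $k_0\ge2d^2$, and derive a contradiction.

\subsection{Measuring the Fluctuations}

Fix an integer $J\le\log n$ and sets $\emptyset=B_0\subset B_1\subset\dots\subset B_J\subset[n]$. Each layer $B_{j+1}\setminus B_j$ consists of $d$ disjoint parts of size $\lfloor n/(2dJ)\rfloor$. Let $H=[n]\setminus B_J$, so $|H|\ge n/2$.

\begin{definition}
For $R$ disjoint from $B_j$, let $\calF_j(R)$ be generated by the edges with one endpoint in $B_j$ and the other in $B_j\cup R$. For $r=|R|\le2d$ put
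\[
\mu_r(j)=(n/k)^r\,\E\big|\E[\rho(R)\mid\calF_j(R)]\big|,\qquad T_j(R)=\operatorname{sign}\E[\rho(R)\mid\calF_j(R)].
\]
\end{definition}

By equivariance, $\mu_r(j)$ does not depend on the choice of $R$.

\begin{lemma}\label{lem:base}
We have $\mu_r(j)\le n^{2d}$ for all $r$, $\mu_s(j)\le2$ for $s\le d$, and $\mu_d(j)\ge1/2$.
\end{lemma}

\begin{proof}
The first bound follows from $|\rho|\le1$. For $s\le d$ we have $\rho(R)\ge0$, so $N_s/k^s\le\mu_s(j)\le2N_s/k^s\le2$.

For $1\le s<d$, apply Cauchy--Schwarz to $x^U$ and $x^U\sum_{i\notin U}x_i$, and average over $G$ and over $|U|=s-1$. This gives $N_s^2\le N_{s-1}(N_{s+1}+N_s)$. Thus the ratio $N_s/N_{s-1}$ drops by at most $1$ when $s$ increases by $1$. At an index with $N_s=k^s$ the ratio is at least $k$. Hence $N_d\ge(k-d)^d\ge k^d/2$.
\end{proof}

\subsection{The Recursive Inequality}

\begin{lemma}[Recursion]\label{lem:rec}
There is $\Lambda=(\log n)^{C_0}$, with $C_0$ absolute, for which the following holds. Let $j<J$, $g\ge1$, $a\ge1$, $0\le t\le a$ and $0\le u\le d-a$. Put $r=u+a+t$ and $r'=u+2a$. For $0\le z\le a$ put
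\[
\lambda_z=4^{g+1}\,n\,p^{\,r'-z+(t-1)/2},\qquad
\nu_z=\begin{cases}\min(t,(z-g)_+)&z<a,\\ t&z=a.\end{cases}
\]
Then
\[
\mu_r(j)^2\le\Lambda^d\sum_{z=0}^{a}k_0^{-t-z}\,\lambda_z^{(t+\nu_z)/2}\,\mu_{r'-z}(j+1)+n^{-10d}.
\]
\end{lemma}

\begin{proof}
Let $U$ range over $u$-tuples of distinct vertices of $H$. Let $A$ and $A'$ range over $a$-tuples of distinct vertices of $H\setminus U$. Let $W=(w_1,\dots,w_t)$ range over the tuples with $w_i$ in the $i$th part of $B_{j+1}\setminus B_j$. The $i$th \emph{window} of $A$ is the set of its entries in positions $i,\dots,i+g$ modulo $a$.

Let $\phi(A,W)$ be a product with one factor for each pair $e=\{v,w_i\}$ with $v\in A$. The factor is $(G_e-p)/(1-p)$ if $v$ is in the $i$th window, and $G_e$ otherwise. Let $\psi(U,W)$ be the product of $G_e$ over all pairs inside $W$ and all pairs between $U$ and $W$. Both functions equal $1$ when $U\cup A\cup W$ is a clique.

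\paragraph{Cauchy--Schwarz.}
Put $P_{U,W}=\sum_A\phi(A,W)\,T_j(U\cup A\cup W)\,x^A$. The polynomials $x^Ux^W$ and $x^UP_{U,W}$ have degree at most $d$, so
\[
\pE[x^Ux^WP_{U,W}]^2\le\rho(U\cup W)\cdot\psi(U,W)\,\pE[x^UP_{U,W}^2].
\]
The factor $\psi$ may be inserted because $\rho(U\cup W)=0$ when $\psi=0$. Applying Cauchy--Schwarz again, over $U$, $W$ and $G$, gives
\begin{equation}\label{eq:cs}
\Big(\sum_{U,A,W}\E\big[\rho\cdot T_j\big](U\cup A\cup W)\Big)^2\le k^{u+t}\sum_{U,A,A'}\E\big[\rho(U\cup A\cup A')\,X_{U,A,A'}\big],
\end{equation}
where
\[
X_{U,A,A'}=\sum_W\psi(U,W)\phi(A,W)\phi(A',W)\,T_j(U\cup A\cup W)\,T_j(U\cup A'\cup W).
\]
There are at least $(n/(3dJ))^r$ triples $(U,A,W)$. So the left side of \eqref{eq:cs} is at least $(3dJ)^{-2r}k^{2r}\mu_r(j)^2$.

\paragraph{Moments of $X$.}
Fix $U,A,A'$ with $|A\cap A'|=z$, and write $X=X_{U,A,A'}$. We claim that for every $m\ge1$,
\begin{equation}\label{eq:mom}
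(\E X^{2m})^{1/2m}\le(2m)^t\lambda_z^{(t+\nu_z)/2}.
\end{equation}
Condition on the edges that meet $B_j$. This fixes the signs $T_j$ and reveals none of the edges in $\phi$ or $\psi$. Expand $X^{2m}$ as a sum over $2m$ tuples $W$, and let $n_i$ be the number of distinct vertices in position $i$.

Call position $i$ \emph{centered} if the $i$th window of $A$ contains a vertex outside $A'$. If a vertex occurs only once in a centered position, some centered edge factor occurs exactly once and the expectation vanishes. So we may assume $n_i\le m$ in centered positions. At most $\nu_z$ positions are not centered. Indeed, for $z<a$ a proper subset of $\mathbb Z_a$ of size $z$ contains at most $(z-g)_+$ windows.

Every distinct edge in a term contributes at most $p$ in absolute expectation if one of its factors is $G_e$, and at most $2p$ otherwise. Each distinct $w$ has $r'-z$ edges to $U\cup A\cup A'$, at most $2(g+1)$ of them of the second kind. Between positions $i$ and $i'$ there are at least $\max(n_i,n_{i'})\ge(n_i+n_{i'})/2$ distinct edges.

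Each position has at most $(2m)^{2m}$ patterns of coincidences, and each pattern has at most $n^{n_i}$ labelings. So a choice of patterns contributes at most $\prod_i\lambda_z^{n_i}$. Since $\lambda_z\ge1$ when $t\ge1$, this is at most $\lambda_z^{m(t+\nu_z)}$. This proves \eqref{eq:mom}.

\paragraph{Conclusion.}
Take $m=\lceil10d\log n\rceil$. By \eqref{eq:mom}, $|X|$ exceeds $2(2m)^t\lambda_z^{(t+\nu_z)/2}$ with probability at most $n^{-20d}$. Also $|X|\le n^d$ always, and $X$ is measurable with respect to $\calF_{j+1}(U\cup A\cup A')$. Therefore
\[
\E[\rho(U\cup A\cup A')X]\le2(2m)^t\lambda_z^{(t+\nu_z)/2}\,(k/n)^{r'-z}\mu_{r'-z}(j+1)+n^{-19d}.
\]
At most $a^{2z}n^{r'-z}$ triples have $|A\cap A'|=z$. Substitute this into \eqref{eq:cs}. The resulting power of $k$ is $(u+t)+(r'-z)-2r=-t-z$, and $k\ge k_0$.
\end{proof}

\subsection{Fixed Degree}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
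Suppose $k\ge k_0=\kappa\sqrt n$, where $\kappa=p^{\beta_d}(\log n)^{C_1}$. The factors hidden by $\lesssim$ below do not depend on $C_1$. Take $g=1$, $J_0=\lceil\log\log n\rceil$ and $J=2J_0+d$. In Lemma~\ref{lem:rec} the coefficient of $\mu_{r'-z}(j+1)$ is then
\begin{align*}
&\lesssim\kappa^{-t}p^{(r't+\binom t2)/2}&&\text{if }z=0,\\
&\lesssim\kappa^{-2t}p^{(u+t)t+\binom t2}&&\text{if }z=a=t,\\
&\lesssim n^{-1/2}p^{-O(1)}&&\text{otherwise.}
\end{align*}

\paragraph{An a priori bound.}
Let $Y_j=\max_r\mu_r(j)$, which is at least $1/2$. For each $r>d$ apply the lemma with $a=t=\lfloor r/2\rfloor$ and $u=r\bmod2$. Together with Lemma~\ref{lem:base}, this gives $Y_j^2\lesssim p^{-O(1)}Y_{j+1}$. Iterate $J_0$ times and use $Y_j\le n^{2d}$. We obtain $Y_j\lesssim p^{-O(1)}$ for $j\le J-J_0$. So at these levels all terms of the third kind sum to $\lesssim n^{-1/2}p^{-O(1)}$, which is negligible in what follows.

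\paragraph{The fluctuation on $2d$-sets is small.}
Put $D=\kappa^{-d}p^{d(3d-1)/4}$. Apply the lemma with $a=t=d$ and $u=0$. The coefficient for $z=0$ is $\lesssim Dp^{d^2/2}\le D$. The coefficient for $z=d$ is $\lesssim D^2$, and $\mu_d\le2$. Hence
\[
\mu_{2d}(j)^2\lesssim D\,\mu_{2d}(j+1)+D^2\qquad(j<J-J_0).
\]
Iterating $J_0$ times gives
\begin{equation}\label{eq:top}
\mu_{2d}(j)\lesssim\kappa^{-d}p^{d(3d-1)/4}\qquad(j\le d).
\end{equation}

\paragraph{The fluctuation on $2d$-sets is large.}
Let $\ell<d$ attain the maximum in \eqref{eq:beta}. Apply the lemma with $t=0$, $u=\ell$ and $a=d-\ell$. Since $\mu_d(0)\ge1/2$, we get $\mu_{2d-\ell}(1)\gtrsim1$.

Now for $r'=2d-\ell+1,\dots,2d$ in turn, apply it with $a=\lfloor r'/2\rfloor$, $u=r'\bmod2$ and $t=a-1=v_{r'}$. Here $r=r'-1$. Inductively $\mu_{r'-1}(j)\gtrsim p^{O(1)}$, so the negligible terms can be dropped, and
\[
\mu_{r'}(j+1)\gtrsim\kappa^{v_{r'}}p^{-e_{r'}/2}\,\mu_{r'-1}(j)^2 .
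\]
Thus $\mu_{2d}(\ell+1)\gtrsim\prod_{i<\ell}\big(\kappa^{v_{2d-i}}p^{-e_{2d-i}/2}\big)^{2^i}$. Comparing with \eqref{eq:top} gives $\kappa\lesssim p^{\beta_d}$. This is a contradiction when $C_1$ is large.
\end{proof}

\subsection{Growing Degree}

When $d$ grows, the terms with $z>0$ are no longer individually negligible. We control them with a weighted maximum.

\begin{proof}[Proof of Proposition~\ref{prop:growing}]
Take
\[
g=\Big\lceil\frac{8d^2}{\log n}\Big\rceil,\qquad J=\Big\lceil2\log\frac{\log n}{d}\Big\rceil+5,\qquad\Delta_0=6Jg+C_1\log\log n ,
\]
where $C_1$ is a large constant. If $c$ is small and $C_2$ is large, then $Jg\le d/20$. Also $\Delta_0\le\Delta$ if $C$ is large. Suppose $k\ge k_0=\sqrt n\,2^{-5d/4+\Delta_0}$. For $1\le j\le J$ define
\[
r_j=2d-(J-j+1)g,\qquad Y_j=\max_{r\le r_j}2^{-d(r_j-r)}\mu_r(j),\qquad K=2^{\Delta_0d/16}.
\]
Apply Lemma~\ref{lem:rec} with $t=0$, $u=Jg$ and $a=d-u$, so that $r=d$ and $r'=r_1$. As $k_0\ge2^{d+1}$, we get $1/4\le2\Lambda^dY_1+n^{-10d}$. Hence $Y_1\ge\Lambda^{-d}/10\ge K^{-1/2}$.

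We claim that if $j<J$ and $Y_j\ge\Lambda^{-d}/10$, then $Y_{j+1}\ge KY_j^2$. Let $r=r_j-h$ attain the maximum in $Y_j$. We have $r>d$, since otherwise Lemma~\ref{lem:base} would give $Y_j\le2^{1-d^2/2}<\Lambda^{-d}/10$.

Choose $u\in\{0,1\}$ so that $t=(r-u-g)/2$ is an integer, and put $a=t+g$. Then $r'=r+g\le2d-1$, $u+a\le d$ and $d/4\le t\le d$. Moreover $\nu_z\le(z-g)_+$ and $\lambda_z=2^z\lambda_0\le n$ for all $z\le a$. Since $t\ge(r-g-1)/2$,
\[
\log\frac{\lambda_0}{k_0^2}\le\frac54(2d-r)+\frac54g+3-2\Delta_0\le\frac54h-\Delta_0 .
\]
It follows that
\[
k_0^{-t-z}\lambda_z^{(t+\nu_z)/2}\le\Big(\frac{\lambda_0}{k_0^2}\Big)^{t/2}2^{2dz}\,n^{-\min(z,g)/2}\le2^{dh-\Delta_0d/8}\,2^{2dz}\,n^{-\min(z,g)/2}.
\]
By definition, $\mu_{r'-z}(j+1)\le2^{d(h+z)}Y_{j+1}$. Our choices of $c$ and $g$ ensure that $2^{3dz}n^{-\min(z,g)/2}\le2^{-z}$ for $z\le d$. So Lemma~\ref{lem:rec} gives
\[
2^{2dh}Y_j^2\le2\Lambda^d\,2^{2dh-\Delta_0d/8}\,Y_{j+1}+n^{-10d}.
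\]
Since $K\ge4\Lambda^d$, the claim follows.

By induction the $Y_j$ increase and $KY_J\ge K^{2^{J-2}}$. But $Y_J\le n^{2d}$, so $(2^{J-2}-1)\Delta_0\le32\log n$. As $\Delta_0\ge8d^2/\log n$, this contradicts the choice of $J$.
\end{proof}

\section{The Matching Lower Bound}\label{sec:lower}

In this section $d$ is fixed. Put
\[
b=2\beta_d,\qquad\kappa=p^{\beta_d}(\log n)^{-C_1},\qquad q=\kappa/\sqrt n,
\]
where $C_1$ is a large constant. Put $\xi_e=G_e/p-1$ and $\chi_e=(G_e-p)/\sqrt{p(1-p)}$. Thus $\xi_e=\sqrt{(1-p)/p}\,\chi_e$. For an edge set $F$, write $\xi_F=\prod_{e\in F}\xi_e$.

\subsection{Admissible Shapes}

Define nondecreasing functions $h$ and $f$ by $h(0)=f(0)=0$ and
\[
h(r)=2h(r-1)+v_r,\qquad f(r)=2f(r-1)+(e_r-bv_r)_+ .
\]
For a vertex set $I$ of a graph, let $\partial I$ be the set of its neighbors outside $I$. Let $E(I)$ be the set of edges with at least one endpoint in $I$.

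\begin{definition}[Admissible]
A graph $\alpha$ with a set $R\subseteq V(\alpha)$ of at most $2d$ \emph{roots} is \emph{admissible} if every $I\subseteq V(\alpha)\setminus R$ with $|\partial I|\le2d$ satisfies
\[
|I|\le h(|\partial I|)\qquad\text{and}\qquad|E(I)|-b|I|\le f(|\partial I|).
\]
\end{definition}

An admissible graph has at most $h(2d)$ non-root vertices, none of them isolated. It has none at all if $|R|\le1$. Admissibility does not depend on the edges inside $R$. It is also \emph{hereditary}: a rooted subgraph is admissible provided that each of its non-roots is a non-root of $\alpha$ and keeps all its edges.

The definition of $\beta_d$ enters only through the following inequality, which is proved in Appendix~\ref{app:exp}.

\begin{lemma}\label{lem:budget}
If $s\le d$ and $s\le r\le2s$, then $f(r)+\binom r2-\binom s2\le b(r-s)$.
\end{lemma}

A \emph{separator} of $S$ from $T$ is a vertex set that meets every path from $S$ to $T$, including paths of length $0$. We use the canonical factorization of \cite{BHK19,PR20}, which is a consequence of Menger's theorem.

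\begin{fact}\label{fact:fac}
Let $S,T$ be vertex sets of a graph $\alpha$. There is a unique \emph{leftmost} minimum separator $U$ of $S$ from $T$, namely one that separates $S$ from every minimum separator. Likewise there is a unique rightmost one $U'$.

The \emph{left part} $\sigma$ consists of $U$, the vertices reachable from $S\setminus U$ without meeting $U$, and the edges incident to those vertices. The \emph{right part} $\sigma'$ is defined symmetrically. The \emph{middle part} $\tau$ consists of $U\cup U'$ and all remaining vertices and edges. Then $U$ is the unique minimum separator of $S$ from $U$ in $\sigma$, the same holds for $U'$ and $T$ in $\sigma'$, and $U$ and $U'$ are both minimum separators of $U$ from $U'$ in $\tau$. Conversely, gluing three such parts along their boundaries gives a graph with exactly this factorization.
\end{fact}

\begin{definition}[Left shape]
A \emph{left shape} is a graph $\sigma$ with a vertex set $S$, where $|S|\le d$, and an ordered tuple $U$ of distinct vertices, such that
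\begin{enumerate}
\item $U$ is the unique minimum separator of $S$ from $U$;
\item every vertex outside $U$ is reachable from $S\setminus U$ without meeting $U$;
\item there are no edges inside $S$ or inside $U$;
\item $\sigma$ is admissible with roots $S\cup U$.
\end{enumerate}
We consider left shapes up to isomorphisms that preserve $S$ and the order of $U$.
\end{definition}

\begin{lemma}[Gluing]\label{lem:glue}
Glue left shapes $(\sigma,S,U)$ and $(\sigma',T,U)$ along $U$, and add any edges inside $U$. The result is admissible with roots $S\cup T$.
\end{lemma}

\begin{proof}
Let $I$ be a set of non-roots with $r=|\partial I|\le2d$. Split it as $I_L\cup I_U\cup I_R$ according to the three sets $V(\sigma)\setminus U$, $U$ and $V(\sigma')\setminus U$. Put $t=|I_U|$. If $I=I_L$ or $I=I_R$, the conditions hold because $\sigma$ and $\sigma'$ are admissible. Otherwise either $t\ge1$, or both $I_L$ and $I_R$ are nonempty.

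Let $N=\partial I\cap(V(\sigma)\setminus U)$. We claim $|N|\ge t+1$. If $t\ge1$, then $(U\setminus I_U)\cup N$ separates $S$ from $U$ in $\sigma$ and differs from $U$, so it is larger than $U$. If $t=0$, then a path from $S\setminus U$ to $I_L$ that avoids $U$ contains a vertex of $N$. In the same way $N'=\partial I\cap(V(\sigma')\setminus U)$ has $|N'|\ge t+1$.

Hence $r\ge2t+2$, so $t\le v_r$. Also $\partial I_L\subseteq(\partial I\setminus N')\cup I_U$, so $|\partial I_L|\le r-1$. Similarly $|\partial I_R|\le r-1$. Therefore $|I|\le2h(r-1)+v_r=h(r)$, and
\[
|E(I)|-b|I|\le2f(r-1)+tr+\binom t2-bt .
\]
The function $tr+\binom t2-bt$ is convex in $t$. On $[0,v_r]$ it is therefore at most $(e_r-bv_r)_+$, and the right side is at most $f(r)$.
\end{proof}

\subsection{The Moment Matrix}

Take disjoint sets of \emph{types} $\Theta_0$ and $\Theta_1$, each of size $h(2d)+d$, and let $\Theta$ be their union. Choose independent weights $y_i$, for $i\in\Theta$, uniformly in $[1,2]$. Put $\omega_{ij}=1$ if $i,j\in\Theta_1$. For all other unordered pairs choose $\omega_{ij}$ independently and uniformly in $[1/4,3/4]$. Define
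\[
w(\alpha,R)=\E_{y,\omega}\sum_{\substack{\varphi:V(\alpha)\to\Theta\\ \varphi(R)\subseteq\Theta_1}}\ \prod_{v\in V(\alpha)}y_{\varphi(v)}\prod_{uv\in E(\alpha)}\omega_{\varphi(u)\varphi(v)} .
\]
These numbers do not depend on $n$ or $p$. Our witness is
\begin{equation}\label{eq:rho}
\rho(R)=\sum_{\alpha}w(\alpha,R)\,q^{|V(\alpha)|}\,\xi_{E(\alpha)},
\end{equation}
where $\alpha$ ranges over the graphs with $R\subseteq V(\alpha)\subseteq[n]$ that are admissible with roots $R$.

We have $\rho(\emptyset)=1$ and $\rho(\{i\})\ge q$, so the objective value is at least $\kappa\sqrt n$. Neither admissibility nor $w$ depends on the edges inside $R$. So $\rho(R)$ contains the factor $\prod_{e\subseteq R}(1+\xi_e)=\prod_{e\subseteq R}G_e/p$, and it vanishes unless $R$ is a clique. It remains to prove $M\succeq0$. From now on we keep only the rows and columns indexed by cliques, since all others are zero.

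Let $\sigma$ be a left shape with $|U|=s$. For a clique $S$ and an $s$-tuple $Z$ of distinct vertices, put
\[
L_\sigma[S,Z]=p^{-\binom{|S|}2+\binom{|S\cap Z|}2}\,q^{|V(\sigma)|-s}\sum\xi_{E(\tilde\sigma)},
\]
where the sum is over the copies $\tilde\sigma$ of $\sigma$ in the complete graph on $[n]$ with boundaries $S$ and $Z$. The power of $p$ accounts for the sum over the edges inside $S$ that are not inside $Z$. Let $D$ be the diagonal matrix with $D[Z,Z]=\prod_{e\subseteq Z}p^{-G_e}$. All error terms will be charged to
\[
P=\sum_\sigma P_\sigma,\qquad P_\sigma=q^{s}L_\sigma DL_\sigma^\top\succeq0 .
\]

\subsection{Every Left Shape Receives Mass}

Fix an $s$-tuple $Z$. For left shapes $(\sigma,S,Z)$ and $(\sigma',T,Z)$, glued along $Z$, put
\[
K_Z(\sigma,\sigma')=\sum_{F\subseteq\binom Z2}w(\sigma\cup F\cup\sigma',\,S\cup T)\,\xi_F .
\]
Call $\sigma$ \emph{compatible} with $Z$ if the entries of $Z$ in the positions of $S\cap Z$ form a clique of $G$. If it is not compatible, then the column $L_\sigma[\cdot,Z]$ is zero.

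\begin{lemma}\label{lem:pd}
There is $c_0>0$, depending only on $d$, such that $K_Z\succeq c_0D[Z,Z]\cdot\mathrm{Id}$ on the compatible shapes.
\end{lemma}

\begin{proof}
For $\varphi:Z\to\Theta$, let $t_\sigma(\varphi)$ be the sum of $\prod_{v\notin Z}y_{\varphi(v)}\prod_{uv\in E(\sigma)}\omega_{\varphi(u)\varphi(v)}$ over all extensions of $\varphi$ to $V(\sigma)$ with $\varphi(S)\subseteq\Theta_1$. Then
\[
K_Z(\sigma,\sigma')=\E_{y,\omega}\sum_{\varphi:Z\to\Theta}\ \prod_{v\in Z}y_{\varphi(v)}\prod_{uv\subseteq Z}\big(1+\omega_{\varphi(u)\varphi(v)}\xi_{uv}\big)\ t_\sigma(\varphi)\,t_{\sigma'}(\varphi).
\]
Each factor $1+\omega\xi_e=1-\omega+\omega G_e/p$ is nonnegative. It is at least $p^{-G_e}/4$ unless $\omega=1$ and $G_e=0$. Call $\varphi$ \emph{good} if $\varphi^{-1}(\Theta_1)$ is a clique of $G$. It follows that $K_Z$ dominates $4^{-d^2}D[Z,Z]$ times the Gram matrix $\E\sum_{\varphi\text{ good}}t_\sigma(\varphi)t_{\sigma'}(\varphi)$. There are boundedly many such Gram matrices, and they do not depend on $n$ or $p$. So it suffices to show that each is nonsingular.

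Suppose $\sum_\sigma c_\sigma t_\sigma(\varphi)=0$, as a polynomial in $y$ and $\omega$, for every good $\varphi$. Among the shapes with $c_\sigma\ne0$, choose $\sigma$ with $Y=S\cap Z$ minimal under inclusion. Among those with this $Y$, choose one with the most non-root vertices. Take an injective $\varphi$ on $V(\sigma)$ that sends $S$ into $\Theta_1$ and all other vertices into $\Theta_0$. Its restriction to $Z$ is good, by compatibility.

Consider the monomial that $\varphi$ contributes to $t_\sigma$. Suppose that $(\sigma',S',Z)$, with $c_{\sigma'}\ne0$, produces the same monomial from the same typing of $Z$. Then $S'\cap Z\subseteq Y$, so $S'\cap Z=Y$. The $y$-variables show that $\sigma'$ is typed injectively, by the same set of types as $\sigma$. Its vertices outside $Z$ with types in $\Theta_0$ are non-roots. By maximality it has no other non-roots, so the vertices with types in $\Theta_1$ are exactly those of $S'$. There are no edges inside $S'$, so the $\omega$-variables determine all edges. Thus $\sigma'=\sigma$. The monomial cannot cancel, which is a contradiction.
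\end{proof}

\subsection{Norm Bounds via Blocks}

A \emph{configuration} $\Gamma$ is a sequence of simple graphs $\Gamma_1,\dots,\Gamma_j$, called blocks, each with an ordered left and right boundary. Consecutive blocks are glued along their boundaries. Further vertices may be identified, but never two vertices of the same block. We require that every vertex of a block lies in one of its boundaries or is incident to one of its edges.

The boundaries of $\Gamma$ are the left boundary of $\Gamma_1$ and the right boundary of $\Gamma_j$. The graph matrix $A_\Gamma$ is indexed by labelings of these two boundaries. Its entry is the sum of $\prod_e\chi_e$, over the edges of all blocks, summed over the injective labelings of $\Gamma$ by $[n]$ that extend the given ones.

Call a vertex of $\Gamma_i$ \emph{early} if it lies in the left boundary of $\Gamma$ or in an earlier block. Define \emph{late} symmetrically. Let $e_i(Z)$ be the number of edges of $\Gamma_i$ inside $Z$.

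\begin{lemma}\label{lem:norm}
For a fixed configuration $\Gamma$, with high probability
\[
\|A_\Gamma\|\lesssim\prod_{i=1}^j\ \max_{Z}\ n^{(|V(\Gamma_i)|-|Z|)/2}\,p^{-e_i(Z)/2},
\]
where $Z$ ranges over the separators in $\Gamma_i$ of the early vertices from the late vertices.
\end{lemma}

\begin{proof}
Expand $\E\operatorname{tr}(A_\Gamma A_\Gamma^\top)^m$ with $m=\lceil\log n\rceil$. Each term is a labeled sequence of $2mj$ blocks. Regard the vertices of the starting boundary as also appearing before the first block and after the last. There are at most $(\log n)^{O(m)}$ patterns of coincidences. Fix one with nonzero expectation, so that every edge appears at least twice. Then each vertex of a block appears before that block or after it.

For each block, let $Z$ be the set of its vertices that appear both before and after it. Take a path in the block from a vertex that appears before to a vertex that appears after. Let $v$ be the first vertex on the path that appears after. If $v$ is not the start of the path, the edge leading to $v$ cannot appear after the block, so it appears before. In either case $v\in Z$. Thus $Z$ separates the early vertices from the late ones. This applies equally to the transposed copies of $\Gamma$.

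Assign a factor $\sqrt n$ to the first and to the last appearance of each vertex outside the starting boundary. The number of labelings is then at most $n^{O(1)}\prod n^{(|V(\Gamma_i)|-|Z|)/2}$, with the product over all $2mj$ blocks. An edge that appears $l\ge2$ times has $|\E\chi_e^l|\le p^{-(l-2)/2}$. Each of its $l-2$ middle appearances lies inside the set $Z$ of the corresponding block. Multiplying these bounds, taking $2m$th roots and applying Markov's inequality proves the lemma.
\end{proof}

Let $M_\Gamma$ be $A_\Gamma$ with $\xi$ in place of $\chi$, multiplied by $q^{N(\Gamma)}$. Here $N(\Gamma)$ is the number of vertices after gluing and before the further identifications. If the boundaries of $\Gamma$ have sizes $s$ and $s'$, define the normalized matrix
\[
\widetilde M_\Gamma=q^{-(s+s')/2}D^{-1/2}M_\Gamma D^{-1/2}.
\]
Call a middle part \emph{trivial} if $V(\tau)=U=U'$ as sets.

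\begin{lemma}\label{lem:middle}
Let $\tau$ be a nontrivial middle part of an admissible graph, with boundaries of size $s\le d$. If $C_1$ is large enough, then $\|\widetilde M_\tau\|=o(1)$ with high probability.
\end{lemma}

\begin{proof}
Put $m=|U\cap U'|$, $r=2s-m$ and $I=V(\tau)\setminus(U\cup U')$. We first remove the factors $D^{-1/2}$.

A pair inside $U\cap U'$ contributes $p^{G_e}$ or $p^{G_e}\xi_e$. This is a diagonal factor of absolute value at most $1$. Any other pair inside $U$ or inside $U'$ contributes either the diagonal factor $p^{G_e/2}\le1$ or the factor $p^{G_e/2}\xi_e$. The latter equals $c\chi_e+c'$ with $|c|,|c'|\le3$. So up to diagonal contractions, $\widetilde M_\tau$ is a combination with bounded coefficients of the matrices
\[
q^{|V(\tau)|-s}\Big(\frac{1-p}p\Big)^{e_0/2}A_{\tau'} .
\]
Here $\tau'$ arises from $\tau$ by deleting all edges inside $U\cap U'$ and some edges inside $U$ or $U'$, and $e_0$ counts the edges of $\tau$ that are inside neither $U$ nor $U'$.

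By heredity, $e_0\le(s-m)^2+b|I|+f(r)$. Every separator $Z$ of $U$ from $U'$ in $\tau'$ contains $U\cap U'$ and has $|Z|\ge s$. Those with $|Z|>s$ lose a factor $n^{1/2}p^{O(1)}$ in Lemma~\ref{lem:norm} and can be ignored. Those with $|Z|=s$ contain at most $\binom s2-\binom m2$ edges. Since $(s-m)^2+\binom s2-\binom m2=\binom r2-\binom s2$, we obtain
\[
\|\widetilde M_\tau\|^2\lesssim\kappa^{2(|I|+r-s)}\,p^{-b|I|-f(r)-\binom r2+\binom s2}\le(\log n)^{-2C_1(|I|+r-s)} .
\]
The last step is Lemma~\ref{lem:budget}. As $\tau$ is nontrivial, $|I|+r-s\ge1$. The factor hidden by $\lesssim$ does not depend on $C_1$.
\end{proof}

\subsection{Intersection Terms}

Expand $L_\sigma M_\Gamma L_{\sigma'}^\top$ as a sum over labelings. Let $\langle\sigma,\Gamma,\sigma'\rangle$ be the part of this sum in which no vertices coincide beyond those identified by $\Gamma$ and by the two gluings.

\begin{lemma}\label{lem:int}
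Let $\sigma,\sigma'$ be left shapes, and let $\tau$ be a middle part of an admissible graph, with matching boundary sizes. Then $\langle\sigma,\tau,\sigma'\rangle-L_\sigma M_\tau L_{\sigma'}^\top$ is a sum of $O(1)$ terms $cL_{\sigma_1}M_\Gamma L_{\sigma_1'}^\top$. In each term $\sigma_1$ and $\sigma_1'$ are left shapes, $|c|\le p^{-O(1)}$, and with high probability $\|\widetilde M_\Gamma\|\lesssim n^{-1/4}p^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be any configuration, and consider a nontrivial pattern of extra coincidences in $L_\sigma M_\Gamma L_{\sigma'}^\top$. Let $S$ and $U$ be the boundaries of $\sigma$. Let $X\supseteq U$ be the set of vertices of $\sigma$ that coincide with a vertex of $\Gamma$ or of $\sigma'$.

Let $Y$ be the leftmost minimum separator of $S$ from $X$ in $\sigma$. Let $\sigma_1$ be the corresponding left part. It is a left shape, by Fact~\ref{fact:fac} and heredity. Let $\zeta$ be the rest of $\sigma$, viewed as a block with left boundary $Y$ and right boundary $U$. We record three properties.
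\begin{enumerate}
\item No vertex of $V(\sigma_1)\setminus Y$ lies in $X$.
\item Every separator of $Y$ from $X$ in $\zeta$ separates $S$ from $X$ in $\sigma$. So it has size at least $|Y|$.
\item If $X\ne U$, then $|Y|>|U|$. Indeed, $Y$ separates $S$ from $U$, and $U$ is the only separator of minimum size. But $U$ does not separate $S$ from $X\setminus U$, by the reachability condition.
\end{enumerate}
If $X=U$, then $\sigma_1=\sigma$ and we omit $\zeta$. Treat $\sigma'$ symmetrically, obtaining $\sigma_1'$ and $\zeta'$. At least one of $\zeta$ and $\zeta'$ is present.

By the first property, the contribution of the pattern is $c\langle\sigma_1,\Gamma',\sigma_1'\rangle$, where $\Gamma'$ is the sequence $(\zeta,\Gamma,\zeta')$ with the identifications of the pattern. The factor $c$ accounts for symmetries and for the powers of $p$ in the definition of $L$, so $|c|\le p^{-O(1)}$. Thus
\[
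\langle\sigma,\Gamma,\sigma'\rangle=L_\sigma M_\Gamma L_{\sigma'}^\top-\sum c\,\langle\sigma_1,\Gamma',\sigma_1'\rangle .
\]
Start from $\Gamma=\tau$ and apply this identity repeatedly. The sum of the two boundary sizes strictly increases at each step and is at most $2d$. So the process stops, with $O(1)$ terms.

It remains to bound the norms. We have $\|D^{-1/2}\|\le1$. If block $i$ has boundary sizes $s_i$ and $s_i'$, then the power of $q$ in $\widetilde M_\Gamma$ is $\sum_i(|V(\Gamma_i)|-(s_i+s_i')/2)$. Since $q\le n^{-1/2}$, Lemma~\ref{lem:norm} bounds the contribution of block $i$ by
\[
p^{-O(1)}\max_Z\,n^{((s_i+s_i')/2-|Z|)/2}.
\]
For the block $\tau$ we have $|Z|\ge s_i=s_i'$, so the power of $n$ is at most $1$. In a block $\zeta$, the vertices of $Y$ are early and those of $X$ are late. So $|Z|\ge|Y|>|U|$, and the power of $n$ is at most $n^{-1/4}$. The same holds for the blocks $\zeta'$. Every term has at least one block of these two kinds.
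\end{proof}

\subsection{Positive Semidefiniteness}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Apply Fact~\ref{fact:fac} to each graph in the expansion \eqref{eq:rho} of $M[S,T]=\rho(S\cup T)$. Sum out the edges inside $S$ that are not inside $U$, and the edges inside $T$ that are not inside $U'$. These edges affect neither the separators, nor admissibility, nor $w$. By heredity, what remains of the left and right parts are left shapes. Hence $M$ is a combination of $O(1)$ matrices $\langle\sigma,\tau,\sigma'\rangle$, with bounded coefficients.

Replace each of these by $L_\sigma M_\tau L_{\sigma'}^\top$ and the error terms of Lemma~\ref{lem:int}. By Lemma~\ref{lem:glue} and the converse in Fact~\ref{fact:fac}, \emph{all} triples with trivial $\tau$ occur. Their products sum to
\[
\sum_{s=0}^d\frac{q^s}{s!}\sum_{Z}\sum_{\sigma,\sigma'}K_Z(\sigma,\sigma')\,L_\sigma[\cdot,Z]\,L_{\sigma'}[\cdot,Z]^\top\ \succeq\ \frac{c_0}{d!}\,P ,
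\]
where $Z$ ranges over ordered $s$-tuples and the inequality is Lemma~\ref{lem:pd}.

There are $O(1)$ other terms. By Lemmas~\ref{lem:middle} and~\ref{lem:int}, with high probability each has the form $cL_\sigma M_\Gamma L_{\sigma'}^\top$ with $|c|\,\|\widetilde M_\Gamma\|=o(1)$. For every vector $u$,
\[
\big|u^\top cL_\sigma M_\Gamma L_{\sigma'}^\top u\big|\le|c|\,\|\widetilde M_\Gamma\|\sqrt{u^\top P_\sigma u}\,\sqrt{u^\top P_{\sigma'}u}\le o(1)\,u^\top Pu .
\]
Therefore $M\succeq(c_0/d!-o(1))P\succeq0$. So $\rho$ is feasible, and its value is at least $\sqrt n\,p^{\beta_d}(\log n)^{-C_1}$.
\end{proof}

\begin{thebibliography}{HKPRS18}
\bibitem[AKS98]{AKS98} N. Alon, M. Krivelevich and B. Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures \& Algorithms}, 1998.
\bibitem[AMP20]{AMP20} K. Ahn, D. Medarametla and A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
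\bibitem[BHK+19]{BHK19} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 2019.
\bibitem[FK03]{FK03} U. Feige and R. Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM J. Comput.}, 2003.
\bibitem[FLS07]{FLS07} M. Freedman, L. Lov\'asz and A. Schrijver. Reflection positivity, rank connectivity, and homomorphism of graphs. \emph{J. Amer. Math. Soc.}, 2007.
\bibitem[HKPRS18]{HKPRS18} S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra and T. Schramm. On the integrality gap of degree-4 sum of squares for planted clique. \emph{ACM Trans. Algorithms}, 2018.
\bibitem[JPR+21]{JPRTX21} C. Jones, A. Potechin, G. Rajendran, M. Tulsiani and J. Xu. Sum-of-squares lower bounds for sparse independent set. FOCS 2021. arXiv:2111.09250.
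\bibitem[Juh82]{Juh82} F. Juh\'asz. The asymptotic behaviour of Lov\'asz' $\vartheta$ function for random graphs. \emph{Combinatorica}, 1982.
\bibitem[KM26]{KM26} D. Kunisky and S. Mao. Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques. arXiv:2609.24780.
\bibitem[KPX24]{KPX24} P. Kothari, A. Potechin and J. Xu. Sum-of-squares lower bounds for independent set in ultra-sparse random graphs. STOC 2024. arXiv:2406.18429.
\bibitem[Lov79]{Lov79} L. Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Trans. Inform. Theory}, 1979.
\bibitem[Pan21]{Pang21} S. Pang. SOS lower bound for exact planted clique. CCC 2021.
\bibitem[PR20]{PR20} A. Potechin and G. Rajendran. Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253.
\bibitem[PX26]{PX26} A. Potechin and J. Xu. Sharp Lov\'asz-Theta bounds on random graphs. arXiv:2609.30064.
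\bibitem[XFQT26]{XFQT26} H. Xu, S. Fu, Y. Qiao and D. Tao. Sharp norms from finite structure: graph matrices and structured chaoses. arXiv:2609.14266.
\end{thebibliography}

\appendix
\section{Deferred Details for the Exponent}\label{app:exp}

\begin{proof}[Proof of Lemma~\ref{lem:budget}]
Taking $\ell=0$ in \eqref{eq:beta} gives $b\ge(3d-1)/2\ge d$.

For $r\le3$ we have $v_r=e_r=0$. For $r\ge4$, the ratio $e_r/v_r=r+(v_r-1)/2$ is increasing and is at most $5r/4-1$. If $4\le r\le d+1$, this is at most $(5d+1)/4\le(3d-1)/2\le b$. So the integers $r\le2d$ with $e_r>bv_r$ form an interval $(2d-\ell,2d]$ with $0\le\ell<d$. Hence $f(r)=0$ for $r\le d$, and by \eqref{eq:beta},
\[
f(2d)=\sum_{i<\ell}2^i(e_{2d-i}-bv_{2d-i})\le d\Big(b-\frac{3d-1}2\Big).
\]
We must show that $f(r)\le\Phi(r,s)$, where
\[
\Phi(r,s)=b(r-s)-\binom r2+\binom s2=(r-s)\Big(b-\frac{r+s-1}2\Big).
\]
If $r\le d$, then $f(r)=0\le\Phi(r,s)$. Now let $r=d+x$ with $1\le x\le d$. Since $b\ge d$, $\Phi(r,s)$ is nonincreasing in $s$ for $s\le d$. So
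\[
\Phi(r,s)\ge\Phi(r,d)\ge x\Big(b-\frac{3d-1}2\Big)\ge\frac xd\,f(2d)\ge\frac xd\,2^{d-x}f(r)\ge f(r).
\]
The last step uses $x2^{d-x}\ge x(d-x+1)\ge d$.
\end{proof}

\begin{lemma}\label{lem:asymp}
We have $\frac54d-O(\log d)\le\beta_d<\frac54d$.
\end{lemma}

\begin{proof}
Twice the fraction in \eqref{eq:beta} is a weighted average. It averages $(3d-1)/2$, with weight $d$, and the ratios $e_{2d-i}/v_{2d-i}$, with weights $2^iv_{2d-i}$. All these numbers are less than $5d/2$, which gives the upper bound.

For the lower bound take $d$ large and $\ell=\lceil\log d\rceil$. Each of the ratios is then $5d/2-O(\log d)$, and their total weight is $\Omega(d^2)$. So the first term lowers the average by only $O(1)$.
\end{proof}

\end{document}
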